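# One Sample Is as Good as the Distribution in XOS Combinatorial Auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buyers with independent random XOS valuations arrive online, and each must be given a bundle on arrival. When the distributions are known, the optimal competitive ratio is $1/2$ for a fixed arrival order and $1-1/e$ for a random order. We show that one sample from each distribution suffices to achieve both ratios exactly, in expected polynomial time with value and demand queries. The best previous single-sample ratio for a fixed order was $1/(6\sqrt3)\approx0.096$. Both results are black-box reductions to offline allocation, hold in the Game of Googol, and extend to divisible items. We also prove a single-sample ratio of $1/(d+1)$ when the allocated goods must be independent in $d$ linear matroids.

## 1. Introduction

There are $m$ items and $n$ buyers. Buyer $i$ has a valuation $r_i$ drawn independently from a distribution $D_i$. The valuations are XOS, that is, maxima of nonnegative additive functions. This class contains all normalized monotone submodular valuations. When a buyer arrives, the algorithm sees her identity and valuation and irrevocably gives her some of the remaining items. The algorithm is *$c$-competitive* if its expected welfare is at least $c\,\mathbb E[\mathrm{OPT}(r)]$, where $\mathrm{OPT}(r)$ is the optimal welfare in hindsight.

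In the *single-sample* model [3], the distributions are unknown. The algorithm receives in advance one independent draw $s_i\sim D_i$ for each buyer. The basic question, with which Chawla and Dang [5] open their paper, is whether this sample can be as powerful as the entire distribution.

### Previous results

**Known distributions.** For a fixed order, Feldman, Gravin and Lucier [13] obtained the ratio $1/2$, which is optimal even for one item. For a uniformly random order, Ehsani, Hajiaghayi, Kesselheim and Singla [10] obtained $1-1/e$. Esfandiari and Hajiaghayi [11] recently proved that $1-1/e$ is optimal for XOS buyers, even if they are i.i.d.

**Samples, fixed order.** One sample gives the ratio $1/2$ for a single item (Rubinstein, Wang and Weinberg [22]) and for single-parameter selection in a matroid (Abdi et al. [1]). For multi-parameter buyers a large gap remained.

- For XOS buyers, Dütting, Kesselheim, Lucier, Reiffenhäuser and Singla [9] obtained $1/576$. Chawla and Dang [5] improved this to $1/(6\sqrt3)$.
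- For unit-demand buyers, Kaplan, Naori and Raz [14] obtained $3-2\sqrt2\approx0.17$.
- Ratios close to $1/2$ required a number of samples that grows with $m$: polynomially many in [9], and $O_\varepsilon(\log\log m)$ for ratio $1/2-\varepsilon$ in the work of Rubinstein and Singla [21]. Those two mechanisms are also truthful.

**Samples, random order.** The best single-sample guarantee we know of for XOS buyers is $1/e$, inherited from secretary algorithms that use no samples [15, 4]. For unit-demand buyers, Marinkovic, Soto and Verdugo [19] obtained $1/2$.

### New results

A *fixed order* is any order chosen independently of the samples, the real valuations and the algorithm's coins, as in [1]. It need not be known in advance.

**Theorem 1.** *For XOS buyers in a fixed order, there is a $1/2$-competitive single-sample algorithm.*

**Theorem 2.** *For XOS buyers in uniformly random order, there is a $(1-1/e)$-competitive single-sample algorithm.*

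Neither ratio can be improved, even with full knowledge of the distributions and unlimited computation. Both algorithms run in expected polynomial time with value and demand queries.

Both ratios also hold for divisible items with the capped-XOS valuations of [5]. In particular, the optimal fixed-order ratio for one divisible item with concave valuations is $1/2$. This value was left between $0.316$ and $1/2$ in [5].

The fixed-order method extends to richer constraints.

**Theorem 3.** *Suppose that each good occupies a subspace of dimension at most $d$, and that the subspaces of all allocated goods must be linearly independent. For XOS buyers in a fixed order, there is a $1/(d+1)$-competitive single-sample algorithm.*

Section 5 gives the precise model. It includes the following cases.

- XOS buyers with a linear matroid constraint on the items sold. The ratio is $1/2$, which is optimal.
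- Intersections of $d$ linear matroids, and linear $d$-matchoids. The ratio $1/(d+1)$ equals the one that MacRury, Nuti and Vondrák [18] recently proved for $d$-matchoids with known distributions.
- Arbitrary valuations over bundles of at most $d$ items. This matches the known-distribution ratio of [8]. For matchings under edge arrivals it gives $1/3$.

**Scope.** We do not claim truthfulness, or guarantees for orders that depend on the realized values. The algorithm of Theorem 3 is not claimed to be efficient.

### The idea

Once buyer $k$ has arrived, we hold two exchangeable valuations $s_k$ and $r_k$. Choose one of them with a fresh coin. Given the unordered pairs, the result is independent of everything the algorithm has done. We therefore have unlimited fresh samples of the past, and one sample of the future.

We condition on the sample of the future and maintain an invariant that is *linear* in the conditional law of the algorithm's state. Linearity lets us remove the conditioning one buyer at a time, with no loss. For random order, we instead let the stored profile perform a random walk between the sample and real valuations, and we analyze the walk backward in time.

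Several ingredients come from earlier work. Equalizing acceptance probabilities follows Alaei [2] and Ezra et al. [12], and exponential attenuation follows Lee and Singla [17]. Profiles mixing samples with real values appear in [19, 1], and profiles drawn from two samples per buyer appear in [6]. Section 5 adapts the dimension invariant and uncrossing method developed for the linear matroid secretary problem [4]; see also [1].

## 2. Preliminaries

**Valuations.** Let $A=\{0,1\}$ for indivisible items and $A=[0,1]$ for divisible items. A bundle is a vector in $A^m$, and every item has supply one. A valuation $v:A^m\to\mathbb R_{\ge0}$ has *supporting prices* if for every bundle $x$ there is $q\in\mathbb R^m_{\ge 0}$ with
$$q\cdot x=v(x)\qquad\text{and}\qquad q\cdot y\le v(y)\quad\text{for all bundles }y\le x .$$

XOS valuations have supporting prices, and so do capped-XOS valuations [5]. For one divisible item, a concave $v$ with $v(0)=0$ is supported at $x>0$ by $q=v(x)/x$. We use only the following consequence, and our algorithms never compute $q$.

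**Lemma 4.** *Let $v$ have supporting prices, let $x$ be a bundle, and let $Y\le x$ be a random bundle with $\mathbb E[Y]\ge cx$. Then $\mathbb E[v(Y)]\ge c\,v(x)$.*

*Proof.* We have $\mathbb E[v(Y)]\ge q\cdot \mathbb E[Y]\ge c\,q\cdot x=c\,v(x)$. ∎

**The Game of Googol** [7, 9]. An adversary fixes an unordered pair of valuations, possibly equal, for each buyer. Independent fair coins decide which member is the sample $s_i$ and which is the real valuation $r_i$. The algorithm sees $s$ in advance and sees $r_i$ when buyer $i$ arrives.

Conditioning the single-sample model on the unordered pairs $\{s_i,r_i\}$ gives exactly this game. It therefore suffices to prove our theorems in the game. **From now on the pairs are fixed.** In the analysis, $s_i$ thus determines $r_i$. A *uniform profile* takes an independent uniform member of each pair. Both $s$ and $r$ are uniform profiles.

**Offline rules.** An *offline rule* maps each profile $v=(v_1,\dots,v_n)$ to finitely supported distributions $\lambda_1(v),\dots,\lambda_n(v)$ over bundles, whose means $x_i(v)\in[0,1]^m$ satisfy
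$$\sum_{i=1}^n x_{ij}(v)\le 1\qquad\text{for every item }j. \tag{1}$$
Its value is
$$\mathrm{Val}(v)=\sum_i\mathbb E_{X\sim\lambda_i(v)}[v_i(X)].$$

An optimal allocation is an offline rule with $\mathrm{Val}=\mathrm{OPT}$. (For divisible items we assume, as in [5], that the optimum is attained.) Any randomized offline allocation algorithm also gives an offline rule, if its random seed is drawn once and reused.

For indivisible items, maximizing $\mathrm{Val}(v)$ subject to (1) is the configuration LP. Its value is at least $\mathrm{OPT}(v)$. For rational values, an optimal solution of polynomial support can be found deterministically in polynomial time with value and demand queries [20]. Here we regard a valuation's deterministic oracle, including its tie-breaking, as part of the valuation. Running times count exponentials and draws from standard distributions as unit-cost operations.

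Theorems 1 and 2, with their efficient and divisible versions, therefore follow from the next statement.

**Theorem 5.** *Suppose that all valuations have supporting prices, and fix any offline rule. In the Game of Googol:*

*(a) For a fixed order, an online algorithm obtains expected welfare at least $\frac12\mathbb E[\mathrm{Val}(r)]$, using $2n$ calls to the rule in expectation.*

*(b) For a uniformly random order, an online algorithm obtains expected welfare at least $(1-\frac1e)\mathbb E[\mathrm{Val}(r)]$, using $O(n\log n)$ calls in expectation.*

For optimality of $1/2$, take one item, divisible or not, and two buyers with linear valuations. The first has value $1$. The second has value $1/\varepsilon$ with probability $\varepsilon$, and $0$ otherwise. Every online algorithm obtains at most $1$ in expectation, while $\mathbb E[\mathrm{OPT}]=2-\varepsilon$. Optimality of $1-1/e$ in Theorem 2 is the result of [11].

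## 3. Fixed order: proof of Theorem 5(a)

Number the buyers in order of arrival. This is only notation: the offline rule always sees the buyers under their original names, and step $i$ does not use the order of the later buyers.

A *resampled past* $W_{<i}=(W_1,\dots,W_{i-1})$ is obtained by setting each $W_k$ to $s_k$ or $r_k$ with a fresh fair coin. The algorithm can draw it at step $i$. Its law does not depend on which member of each pair is the sample. Hence it is independent of $s$ and of all earlier coins of the algorithm.

For $1\le i\le n+1$ define
$$\ell_{ij}=\mathbb E_{W_{<i}}\Big[\sum_{k<i}x_{kj}(W_{<i},s_{\ge i})\Big].$$
This is a function of $s_{\ge i}$, and it lies in $[0,1]$ by (1). Let $Z_{ij}$ be the amount of item $j$ remaining just before step $i$, so $Z_{1j}=1$.

> **Algorithm 1.** When buyer $i$ arrives:
>
> 1. Draw a resampled past $W_{<i}$, and then a tentative bundle $X_i\sim\lambda_i(W_{<i},r_i,s_{>i})$.
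> 2. With fresh randomness, draw $\xi_i\in\{0,1\}^m$ such that $\xi_{ij}=1$ with probability $1/(2-\ell_{ij})$.
> 3. Allocate the bundle $Y_i$ given by $Y_{ij}=X_{ij}Z_{ij}\xi_{ij}$.

We have $Y_{ij}\le\min(X_{ij},Z_{ij})$, so the allocation is feasible. For indivisible items all these quantities lie in $\{0,1\}$.

**Lemma 6.** *For every item $j$,*
$$\mathbb E[Z_{ij}\mid s_{\ge i}]=1-\tfrac12\ell_{ij}\qquad(1\le i\le n+1), \tag{2}$$
$$\mathbb E[Y_{ij}\mid s_{\ge i},X_i]=\tfrac12X_{ij}\qquad(1\le i\le n). \tag{3}$$

*Proof.* Equation (2) holds for $i=1$ because $\ell_{1j}=0$. Assume it holds for some $i\le n$.

Condition on $s$ and on all coins used before step $i$. This fixes $Z_i$. The vectors $X_i$ and $\xi_i$ are then independent, and their laws depend only on $s_{\ge i}$. Consequently $Z_i$, $X_i$ and $\xi_i$ are mutually independent given $s_{\ge i}$. Thus
$$\mathbb E[Y_{ij}\mid s_{\ge i},X_i]=X_{ij}\cdot\Big(1-\frac{\ell_{ij}}2\Big)\cdot\frac1{2-\ell_{ij}}=\frac{X_{ij}}2,$$
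which is (3).

Since $Z_{i+1,j}=Z_{ij}-Y_{ij}$, averaging over $s_i$ gives
$$\mathbb E[Z_{i+1,j}\mid s_{>i}]
=1-\frac12\,\mathbb E\Big[\sum_{k<i}x_{kj}(W_{<i},s_i,s_{>i})+x_{ij}(W_{<i},r_i,s_{>i})\ \Big|\ s_{>i}\Big].$$
Given $s_{>i}$, each of $(W_{<i},s_i)$ and $(W_{<i},r_i)$ has the law of $W_{<i+1}$. By linearity, the last expectation equals $\ell_{i+1,j}$. This proves (2) for $i+1$. ∎

**Welfare.** Conditioning on $s_{\ge i}$ fixes $r_i$. Lemma 4 and (3) therefore give $\mathbb E[r_i(Y_i)]\ge\frac12\mathbb E[r_i(X_i)]$. The profile $(W_{<i},r_i,s_{>i})$ is uniform, and its $i$-th coordinate is $r_i$. Hence $\sum_i\mathbb E[r_i(X_i)]=\mathbb E[\mathrm{Val}(r)]$, and the welfare bound follows.

**Implementation.** Step 2 can be performed exactly without computing $\ell_{ij}$. Draw an integer $K\ge0$ with $\Pr[K=h]=2^{-h-1}$, and draw $K$ fresh resampled pasts $W^1_{<i},\dots,W^K_{<i}$. For each item $j$, set $\xi_{ij}=1$ with probability
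$$\prod_{h=1}^K\ \sum_{k<i}x_{kj}(W^h_{<i},s_{\ge i}).$$
The overall probability is $\sum_{h\ge0}2^{-h-1}\ell_{ij}^{\,h}=1/(2-\ell_{ij})$. The coordinates of $\xi_i$ are correlated, which the analysis allows. Since $\mathbb E[K]=1$, each buyer costs two calls to the rule in expectation. This proves Theorem 5(a). ∎

## 4. Random order: proof of Theorem 5(b)

The algorithm draws $n$ independent rate-one exponential variables and assigns the $h$-th smallest to the $h$-th arriving buyer. Because the order is uniform, the resulting arrival times $T_1,\dots,T_n$ are independent rate-one exponentials.

Buyer $k$ has a clock that first rings at $T_k$. After that it rings according to a fresh rate-one Poisson process, simulated by the algorithm. The clocks are thus independent rate-one Poisson processes, independent of $s$.

Define a right-continuous path of profiles $w(u)$, $u\ge0$. It starts at $w(0)=s$. Whenever clock $k$ rings, coordinate $k$ switches to the other member of its pair. In particular $w_k(T_k)=r_k$. Up to time $u$ the path uses only samples and the valuations of buyers who have arrived, so the algorithm can maintain it.

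Let $Z_{ij}$ again denote the amount of item $j$ remaining when buyer $i$ arrives.

> **Algorithm 2.** When buyer $i$ arrives:
>
> 1. Draw a tentative bundle $X_i\sim\lambda_i(w(T_i))$.
> 2. For each item $j$, draw a fresh bit $\xi_{ij}$ with mean
> $$a_{ij}=\exp\Big(-\int_0^{T_i}e^{-u}\,x_{ij}(w(u))\,du\Big).$$
> 3. Allocate $Y_{ij}=X_{ij}Z_{ij}\xi_{ij}$.

The allocation is feasible as before. The rule is called once at the start and once per ring, until every clock has rung. By the coupon collector bound, this is $O(n\log n)$ calls in expectation.

Step 3 gives $Z_{ij}=\prod_{k:T_k<T_i}(1-X_{kj}\xi_{kj})$. Given $s$ and the clocks, all tentative bundles and all bits are independent. Therefore
$$\mathbb E[Y_{ij}\mid s,\text{clocks},X_i]=X_{ij}\Gamma_{ij},\qquad
\Gamma_{ij}:=a_{ij}\prod_{k:\,T_k<T_i}\big(1-a_{kj}\,x_{kj}(w(T_k))\big). \tag{4}$$

For fixed clocks, $w(T_i)$ is obtained from $s$ by switching a fixed set of coordinates. So $w(T_i)$ is a uniform profile, independent of the clocks.

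The factors in (4) can be highly dependent, since a single switch can change the whole offline solution. The next lemma handles this by running time backward.

**Lemma 7.** *For every buyer $i$, item $j$, time $\tau>0$ and possible profile $v$,*
$$\mathbb E[\Gamma_{ij}\mid T_i=\tau,\ w(T_i)=v]\ \ge\ \exp\big(-(1-e^{-\tau})\big).$$

*Proof.* Work under this conditioning. For $k\ne i$, let $N_k$ be the set of rings of clock $k$ in $(0,\tau)$. Since $w(T_i)$ is independent of the clocks, the $N_k$ are independent rate-one Poisson processes. Almost surely they are finite and disjoint.

For $0\le u<\tau$, the profile $w(u)$ is obtained from $v$ by switching coordinate $i$ once and switching each coordinate $k\neq i$ exactly $|N_k\cap(u,\tau)|$ times. Hence
$$x_k(u):=x_{kj}(w(u))$$
depends only on the rings in the *open* interval $(u,\tau)$.

For every buyer $k$, define
$$G_k(u)=\exp\Big(\int_u^\tau e^{-z}x_k(z)\,dz\Big),\qquad b_k(u)=x_k(u)G_k(u).$$
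For $k\ne i$, let $c_k(u)=b_k(\rho)$, where $\rho$ is the first point of $N_k\cap(u,\tau)$. If there is no such point, let $c_k(u)=0$. Put
$$M_k(u)=G_k(u)-e^{-u}c_k(u),\qquad h_k(u)=e^{-u}\big(b_k(u)-c_k(u)\big),\qquad M(u)=\prod_{k\ne i}M_k(u).$$
All these functions are bounded, and their values at $u$ depend only on $u$ and the rings in $(u,\tau)$.

*Step 1: $\mathbb E[M(0)]=1$.* Directly from the definitions:

- Between rings, $M_k'(u)=-e^{-u}b_k(u)+e^{-u}c_k(u)=-h_k(u)$.
- At $u\in N_k$ we have $c_k(u-)=b_k(u)$, so $M_k(u)-M_k(u-)=h_k(u)$.
- $M_k$ is continuous at all other points, and $M_k(\tau-)=1$.

No two of the $M_k$ jump at the same time. With $H_k=h_k\prod_{l\ne i,k}M_l$, the product rule gives
$$1-M(0)=\sum_{k\ne i}\Big(\sum_{u\in N_k}H_k(u)-\int_0^\tau H_k(u)\,du\Big). \tag{5}$$

The Mecke equation [16, Theorem 4.1] states that, for a rate-one Poisson process $N$ on $(0,\tau)$ and a bounded measurable function $H$,
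$$\mathbb E\sum_{u\in N}H(u,N)=\int_0^\tau\mathbb E\,H(u,N\cup\{u\})\,du .$$
Apply it to $N_k$ with the other clocks fixed. Adding a ring at $u$ does not change $H_k(u)$, which depends only on the rings strictly after $u$. So each term in parentheses in (5) has mean zero, and $\mathbb E[M(0)]=1$.

*Step 2: comparison with $\Gamma_{ij}$.* Let $k\ne i$. If $T_k<\tau$, then $c_k(0)=x_k(T_k)G_k(T_k)$ and $G_k(T_k)/G_k(0)=a_{kj}$. Hence
$$M_k(0)=G_k(0)\big(1-a_{kj}x_k(T_k)\big).$$
Otherwise $M_k(0)=G_k(0)$. In both cases $M_k(0)\ge0$. Also $a_{ij}=1/G_i(0)$. Using (1),
$$\Gamma_{ij}=\frac{M(0)}{\prod_{k=1}^nG_k(0)}
=M(0)\exp\Big(-\int_0^\tau e^{-z}\sum_{k=1}^nx_k(z)\,dz\Big)
\ \ge\ M(0)\exp\big(-(1-e^{-\tau})\big).$$
Taking expectations proves the lemma. ∎

Since $T_i$ is independent of $w(T_i)$, Lemma 7 gives
$$\mathbb E[\Gamma_{ij}\mid w(T_i)]\ge\int_0^\infty e^{-\tau}\exp\big(-(1-e^{-\tau})\big)\,d\tau=\int_0^1e^{-t}\,dt=1-\frac1e .$$
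Given $w(T_i)$, the bundle $X_i$ is independent of $s$ and the clocks, and hence of $\Gamma_{ij}$. By (4),
$$\mathbb E[Y_i\mid w(T_i),X_i]\ge(1-1/e)X_i .$$
The profile $w(T_i)$ is uniform, and its $i$-th coordinate is $r_i$. Lemma 4 now yields
$$\sum_i\mathbb E[r_i(Y_i)]\ge\Big(1-\frac1e\Big)\sum_i\mathbb E[r_i(X_i)]=\Big(1-\frac1e\Big)\mathbb E[\mathrm{Val}(r)].$$
This proves Theorem 5(b). ∎

## 5. Linear independence constraints: proof of Theorem 3

### 5.1 The model

Let $V_1,\dots,V_p$ be finite-dimensional vector spaces, possibly over different fields. A *subspace* will mean a tuple containing one subspace of each $V_c$. Sums, intersections and inclusions are componentwise, and $\dim$ is the total dimension. Write $V=(V_1,\dots,V_p)$. The identity $\dim(B+C)+\dim(B\cap C)=\dim B+\dim C$ still holds.

There is a finite set of indivisible goods. Each good $g$ has a known subspace $\langle g\rangle$ with $1\le\dim\langle g\rangle\le d$. For a set $X$ of goods, let $\langle X\rangle=\sum_{g\in X}\langle g\rangle$. Call $X$ *independent* if $\dim\langle X\rangle=\sum_{g\in X}\dim\langle g\rangle$.

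Buyers have XOS valuations over the goods. An allocation is feasible if its bundles are disjoint and their union is independent. The benchmark $\mathrm{OPT}$ is the largest welfare of a feasible allocation.

The cases listed in the introduction arise as follows.

- Suppose each good is constrained by at most $d$ linear matroids. Delete goods that are loops in some matroid. Use one space $V_c$ per matroid, and let $\langle g\rangle$ consist of the lines spanned by the vectors representing $g$. An unconstrained good gets a private line.
- For bundles of at most $d$ items, let the goods be the nonempty such bundles, with their coordinate subspaces in $\mathbb R^m$. Each buyer is unit-demand, and hence XOS, over these goods.

Throughout this section $\alpha=1/(d+1)$, so that $1-\alpha=\alpha d$.

### 5.2 Chain prices

A *chain price* is a function on subspaces of the form
$$\varphi(S)=\int_0^\infty\dim(S\cap U_t)\,dt,$$
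where $(U_t)_{t\ge0}$ is a nonincreasing family of subspaces that is eventually zero. Write $\bar\varphi(S)=\varphi(S)-\alpha\varphi(V)$.

**Lemma 8.** *Let $\varphi$ be a chain price, $F$ a subspace, and $\delta\ge0$. Put*
$$\Delta(S)=\begin{cases}\varphi(S+F)-\varphi(S)-\varphi(F)&\text{if }S\cap F=0,\\ \infty&\text{otherwise.}\end{cases}$$
*There is a chain price $\psi$ with $\psi(V)=\varphi(V)+\delta\dim F$ such that, for every subspace $S$,*
$$0\le\min\{\delta,\Delta(S)\}\le\psi(S)-\varphi(S)\le\Delta(S).$$

*Proof.* For any subspaces $B,C,D$,
$$\dim(C\cap(B+D))-\dim(C\cap B)=\dim(D\cap(B+C))-\dim(D\cap B), \tag{6}$$
because both sides equal $\dim(B+C)+\dim(B+D)-\dim(B+C+D)-\dim B$.

Set $U_t=V$ for $t<0$, and let $P_t=F\cap U_t$. Let $\psi$ be the chain price of the family $(U_t+P_{t-\delta})_{t\ge0}$. Fix $S$ and put $Q_t=F\cap(S+U_t)\supseteq P_t$. Applying (6) with $(B,C,D)=(U_t,S,P_{t-\delta})$ gives
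$$\psi(S)-\varphi(S)=\int_0^\infty\big(\dim(P_{t-\delta}\cap Q_t)-\dim P_t\big)\,dt. \tag{7}$$
The integrand is nonnegative. For $S=V$ we have $Q_t=F$, and the integral equals $\int_{-\delta}^0\dim P_t\,dt=\delta\dim F$.

Next we claim that
$$\Delta(S)=\int_0^\infty(\dim Q_t-\dim P_t)\,dt. \tag{8}$$
If $S\cap F=0$, this is (6) with $(B,C,D)=(S,U_t,F)$. Otherwise the integrand is eventually $\dim(S\cap F)\ge1$, and both sides are infinite. Comparing (7) and (8) gives $0\le\psi(S)-\varphi(S)\le\Delta(S)$.

If $Q_t\subseteq P_{t-\delta}$ for all $t\ge0$, then $\psi(S)-\varphi(S)=\Delta(S)$ and we are done. Otherwise, for some $t_0\ge0$, some vector $z$ of one of the spaces $V_c$ lies in $Q_{t_0}$ but not in $P_{t_0-\delta}$. Let $a=\sup\{t:z\in P_t\}$. Then $0\le a\le t_0-\delta$. For every $t\in(a,a+\delta)$, the vector $z$ lies in $P_{t-\delta}\cap Q_t$ but not in $P_t$. So the integral in (7) is at least $\delta$. ∎

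**Lemma 9.** *Let $\varphi$ be a chain price, $X$ an independent set of goods, and $q\in\mathbb R^X_{\ge0}$. Write $q(Y)=\sum_{g\in Y}q_g$. There is a chain price $\psi\ge\varphi$ with the following property. For every subspace $S$, some $Y\subseteq X$ with $S\cap\langle Y\rangle=0$ satisfies*
$$\bar\varphi(S+\langle Y\rangle)-q(Y)+\alpha q(X)\ \le\ \bar\psi(S)+\alpha\varphi(\langle X\rangle). \tag{9}$$

*Proof.* We use induction on $|X|$. For $X=\emptyset$, take $\psi=\varphi$. Otherwise pick $g\in X$, and put $X'=X\setminus\{g\}$, $F=\langle g\rangle$ and $\delta=\max\{0,q_g-\varphi(F)\}$. Let $\Delta$ and the chain price $\varphi'\ge\varphi$ be given by Lemma 8.

We first show that for every subspace $S'$, some $Y''\subseteq\{g\}$ with $S'\cap\langle Y''\rangle=0$ satisfies
$$\bar\varphi(S'+\langle Y''\rangle)-q(Y'')+\alpha q_g\le\bar\varphi'(S')+\alpha\varphi(F), \tag{10}$$
where $\bar\varphi'=\varphi'-\alpha\varphi'(V)$. Take $Y''=\{g\}$ if $\Delta(S')<\delta$, and $Y''=\emptyset$ otherwise. In the first case $\delta>0$, so $q_g=\varphi(F)+\delta$. In both cases,
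$$\varphi(S'+\langle Y''\rangle)-q(Y'')=\varphi(S')+\min\{\delta,\Delta(S')\}-\delta\le\varphi'(S')-\delta .$$
Add the inequality $\alpha q_g\le\alpha\varphi(F)+\alpha\delta$. Since $(1-\alpha)\delta=\alpha d\delta\ge\alpha(\varphi'(V)-\varphi(V))$, we obtain (10).

Now apply the induction hypothesis to $\varphi'$ and $X'$. It gives a chain price $\psi\ge\varphi'$ and, for each $S$, a set $Y'\subseteq X'$. Apply (10) with $S'=S+\langle Y'\rangle$, and let $Y=Y'\cup Y''$. Then $S\cap\langle Y\rangle=0$. Adding the two inequalities bounds the left side of (9) by
$$\bar\psi(S)+\alpha\varphi'(\langle X'\rangle)+\alpha\varphi(F).$$
Finally, $\langle X'\rangle\cap F=0$ because $X$ is independent. The upper bound in Lemma 8 gives
$$\varphi'(\langle X'\rangle)\le\varphi(\langle X'\rangle)+\Delta(\langle X'\rangle)=\varphi(\langle X\rangle)-\varphi(F).$$
This proves (9). ∎

### 5.3 The algorithm and its invariant

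For each profile $v$, fix an optimal feasible allocation $(O_1(v),\dots,O_n(v))$. Number the buyers in order of arrival. Let $S_i$ be the sum of the subspaces of the goods allocated before step $i$.

At step $i$, the algorithm draws a resampled past and sets $X_i=O_i(W_{<i},r_i,s_{>i})$. It then allocates a random set $Y_i\subseteq X_i$ with $S_i\cap\langle Y_i\rangle=0$. This preserves feasibility. The set $Y_i$ is drawn from a *kernel*, which specifies a distribution over such sets for each value of $(s_i,S_i,X_i)$. The kernel may depend on $s_{>i}$.

We choose the kernels so that
$$\Pr[g\in Y_i\mid s_{\ge i},X_i]\ge\alpha\qquad\text{for all }g\in X_i, \tag{R$_i$}$$
and so that, for every subspace $U$,
$$\mathbb E[\dim(S_i\cap U)\mid s_{\ge i}]+\alpha\sum_{k\ge i}\mathbb E_{W_{<i}}\big[\dim\big(\langle O_k(W_{<i},s_{\ge i})\rangle\cap U\big)\big]\le\alpha\dim U. \tag{I$_i$}$$
The second term reserves room for the buyers still to come. Condition $(\mathrm I_1)$ holds because $S_1=0$ and the subspaces $\langle O_k(s)\rangle\cap U$ form a direct sum inside $U$.

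**Lemma 10.** *If $(\mathrm I_i)$ holds, then for each value of $s_{>i}$ there is a kernel for which $(\mathrm R_i)$ and $(\mathrm I_{i+1})$ hold.*

*Proof.* Condition on $s_{>i}$ throughout. The kernels form a polytope, and the required conditions are linear inequalities on it. There are finitely many distinct inequalities, because $U$ enters only through $\dim U$ and the integers $\dim(\langle X\rangle\cap U)$ for sets $X$ of goods.

Suppose no kernel satisfies them all. By the minimax theorem, some nonnegative combination of the inequalities is strictly violated by every kernel. By compactness we may perturb the multipliers to be rational, and then scale them to be integers.

The multipliers of $(\mathrm I_{i+1})$ then describe a finite multiset $\mathcal U$ of subspaces. Put
$$\varphi(S)=\sum_{U\in\mathcal U}\dim(S\cap U),\qquad f_k=\mathbb E\big[\varphi(\langle O_k(W_{<i+1},s_{>i})\rangle)\big].$$
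Dividing the multipliers of $(\mathrm R_i)$ by the probability of the corresponding value of $(s_i,X_i)$ gives weights $q\ge0$ that depend on $(s_i,X_i)$. The violation says that every kernel satisfies
$$\mathbb E\big[\varphi(S_i+\langle Y_i\rangle)-\alpha\varphi(V)-q(Y_i)+\alpha q(X_i)\big]+\alpha\sum_{k>i}f_k>0. \tag{11}$$

*Uncrossing.* If $\mathcal U$ contains incomparable subspaces $U$ and $U'$, replace them by $U\cap U'$ and $U+U'$. This preserves $\varphi(V)=\sum_{U\in\mathcal U}\dim U$. It does not decrease any $\varphi(S)$, because $(S\cap U)+(S\cap U')\subseteq S\cap(U+U')$. So (11) is preserved.

Each replacement strictly increases the bounded integer $\sum_{U\in\mathcal U}(\dim U)^2$. The process therefore ends with a chain, and we may assume that $\varphi$ is a chain price.

*A kernel contradicting (11).* For each value of $(s_i,X_i)$, apply Lemma 9 to $\varphi$, $X_i$ and $q$. It gives a chain price $\psi\ge\varphi$, which depends on $(s_i,X_i)$ but not on $S_i$. Let the kernel choose the set $Y$ that the lemma provides for $S=S_i$.

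The tuple $(W_{<i},r_i)$ has the law of $W_{<i+1}$, so $\mathbb E[\varphi(\langle X_i\rangle)]=f_i$. By (9), the left side of (11) is at most
$$\mathbb E[\bar\psi(S_i)]+\alpha\sum_{k\ge i}f_k. \tag{12}$$

As in Lemma 6, $S_i$ and $X_i$ are independent given $s_{\ge i}$. We may therefore integrate $(\mathrm I_i)$ along the chain defining $\psi$. Using $\psi\ge\varphi$, we get
$$\mathbb E[\bar\psi(S_i)\mid s_i,X_i]\le-\alpha\sum_{k\ge i}\mathbb E_{W'_{<i}}\big[\varphi(\langle O_k(W'_{<i},s_i,s_{>i})\rangle)\big],$$
where $W'_{<i}$ is a fresh resampled past. Averaging over $(s_i,X_i)$ gives $\mathbb E[\bar\psi(S_i)]\le-\alpha\sum_{k\ge i}f_k$. So (12) is at most zero, contradicting (11). ∎

*Proof of Theorem 3.* At each step, use the lexicographically least kernel allowed by Lemma 10. Order the kernel's coordinates using fixed total orders on valuations, on sets of goods, and on their spans.

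We check that this is an online algorithm. Suppose inductively that the law of $S_i$ given $s_{\ge i}$ is determined by $s_{\ge i}$ and the unordered pairs of buyers $1,\dots,i-1$. Then the linear system at step $i$ is determined by $s_{>i}$ and the unordered pairs of buyers $1,\dots,i$. So are the chosen kernel and the law of $S_{i+1}$ given $s_{>i}$. All this information is available when buyer $i$ arrives.

By $(\mathrm R_i)$ and Lemma 4, $\mathbb E[r_i(Y_i)]\ge\alpha\,\mathbb E[r_i(X_i)]$. Since $(W_{<i},r_i,s_{>i})$ is a uniform profile, $\sum_i\mathbb E[r_i(X_i)]=\mathbb E[\mathrm{OPT}(r)]$. ∎

## 6. Open problems

1. Is $1/2$ achievable from one sample when the order may adapt to the realized valuations?
2. Does Theorem 3 hold for matroids that are not linear? Both the uncrossing step and Lemma 8 use the subspace structure.
3. Is one sample as good as the distribution for subadditive buyers? Lemma 4 fails for them. Chawla and Dang [6] obtain the single-sample ratio $1/120$.

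## References

1. H. Abdi, K. Banihashem, M. Hajiaghayi, Z. Huang, D. Mittal, S. Singla. As easy as rank one: optimal algorithms for matroid secretary and single-sample matroid prophet. arXiv:2611.08869, 2026.
2. S. Alaei. Bayesian combinatorial auctions: expanding single buyer mechanisms to many buyers. *SIAM J. Comput.*, 2014.
3. P. Azar, R. Kleinberg, S. M. Weinberg. Prophet inequalities with limited information. SODA 2014.
4. K. Bérczi, S. Dughmi, V. Livanos, J. A. Soto, V. Verdugo. The strong secretary conjecture is true for linear matroids. arXiv:2609.20797, 2026.
5. S. Chawla, T. Dang. Single-sample prophet inequalities: a combinatorial to single-item reduction. arXiv:2610.03660, 2026.
6. S. Chawla, T. Dang. A constant-factor single-sample prophet inequality for subadditive valuations. arXiv:2611.31685, 2026.
7. J. Correa, A. Cristi, B. Epstein, J. A. Soto. The two-sided game of googol and sample-based prophet inequalities. SODA 2020.
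8. J. Correa, A. Cristi, A. Fielbaum, T. Pollner, S. M. Weinberg. Optimal item pricing in online combinatorial auctions. IPCO 2022.
9. P. Dütting, T. Kesselheim, B. Lucier, R. Reiffenhäuser, S. Singla. Online combinatorial allocations and auctions with few samples. FOCS 2024.
10. S. Ehsani, M. Hajiaghayi, T. Kesselheim, S. Singla. Prophet secretary for combinatorial auctions and matroids. SODA 2018.
11. H. Esfandiari, M. Hajiaghayi. Prophet secretary for matroids and XOS valuations: a separation at 1−1/e and a 0.6767 guarantee for i.i.d. weights. arXiv:2611.06891, 2026.
12. T. Ezra, M. Feldman, N. Gravin, Z. G. Tang. Online stochastic max-weight matching: prophet inequality for vertex and edge arrival models. EC 2020.
13. M. Feldman, N. Gravin, B. Lucier. Combinatorial auctions via posted prices. SODA 2015.
14. H. Kaplan, D. Naori, D. Raz. Online weighted matching with a sample. SODA 2022.
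15. T. Kesselheim, K. Radke, A. Tönnis, B. Vöcking. An optimal online algorithm for weighted bipartite matching and extensions to combinatorial auctions. ESA 2013.
16. G. Last, M. Penrose. *Lectures on the Poisson Process.* Cambridge University Press, 2017.
17. E. Lee, S. Singla. Optimal online contention resolution schemes via ex-ante prophet inequalities. ESA 2018.
18. C. MacRury, P. Nuti, J. Vondrák. Prophet inequalities and online contention resolution for matchoids. arXiv:2609.20939, 2026.
19. J. Marinkovic, J. A. Soto, V. Verdugo. Online combinatorial assignment in independence systems. IPCO 2024.
20. N. Nisan, I. Segal. The communication requirements of efficient allocations and supporting prices. *J. Economic Theory*, 2006.
21. A. Rubinstein, S. Singla. Improved combinatorial auctions with and without samples. arXiv:2610.17517, 2026.
22. A. Rubinstein, J. Z. Wang, S. M. Weinberg. Optimal single-choice prophet inequalities from samples. ITCS 2020.
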